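\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\newtheorem*{thmA}{Theorem 1}
\newtheorem*{thmB}{Theorem 2}
\newtheorem*{thmC}{Theorem 3}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Ext}{Ext}

\title[Toric threefolds and exceptional collections]{Toric threefolds without full exceptional collections of line bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct smooth projective toric threefolds which have no full exceptional collection of line bundles, strong or not. They are obtained from $\PP^1\times\PP^2$ by blowing up a point and then a sequence of invariant curves. We show that exceptional collections of line bundles can be contracted along these blow-ups, we attach to each collection a cyclic sequence of integers, and we bound the number of blow-ups which a full collection can survive. It follows that every smooth projective toric variety of dimension $n$ has a full exceptional collection of line bundles if and only if $n\le 2$.
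\end{abstract}

\maketitle

\section{Introduction}

We determine the dimensions in which every smooth projective toric variety has a full exceptional collection of line bundles. Such collections always exist on toric curves and surfaces. We show that they can fail to exist on threefolds, and in each higher dimension.

The question goes back to King \cite{Ki}, who conjectured that a smooth complete toric variety has a full \emph{strong} exceptional collection of line bundles. The conjecture holds for Picard number at most two \cite{CM}, and for toric Fano varieties of dimension three \cite{BT,U} and four \cite{P}; see \cite{BH} for toric stacks. Hille and Perling disproved it with a toric surface \cite{HP1}, and further counterexamples are due to Micha{\l}ek \cite{Mi}.

Without the word ``strong'', the situation is different. Kawamata showed that every smooth projective toric variety has a full exceptional collection in its derived category \cite{Ka}. On a toric surface one can always choose such a collection to consist of line bundles \cite{HP2}. On the other hand, Efimov found toric Fano varieties of Picard number three on which all exceptional collections of line bundles are too short to be full \cite{E}. His examples have large dimension, and by the results just quoted there is no Fano example of dimension three or four. To our knowledge, it has remained open whether every smooth projective toric threefold has a full exceptional collection of line bundles.

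To state our answer, we use a tower of smooth projective toric threefolds
\[
\cdots\longrightarrow X_3\longrightarrow X_2\longrightarrow X_1\longrightarrow \PP^1\times\PP^2,
\]
in which $X_1$ is the blow-up of a fixed point and $X_{r+1}$ is the blow-up of an invariant curve $C_r\subset X_r$, see Definition \ref{def tower}. The group $K_0(X_r)$ has rank $2r+6$. Let $\ell(r)$ be the largest length of an exceptional collection of line bundles on $X_r$. Our main results are the following.

\begin{thmA}\it
For $r\ge 1420$ we have $\ell(r)<\rk K_0(X_r)$, so that $X_r$ has no full exceptional collection of line bundles. Moreover, $\rk K_0(X_r)-\ell(r)$ tends to infinity with $r$.
\end{thmA}

\begin{thmB}\it
Let $n\geq 1$. There exists a smooth projective toric variety of dimension $n$ without a full exceptional collection of line bundles if and only if $n\ge3$.
\end{thmB}

On surfaces, a full exceptional collection of line bundles can be carried through any blow-up of a point by the augmentations of \cite{HP2}. This has no analogue for curves in threefolds.

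\begin{thmC}\it
There are a smooth projective toric threefold $X$ and an invariant curve $C\subset X$ such that $X$ has a full exceptional collection of line bundles and the blow-up of $X$ along $C$ has none.
\end{thmC}

Efimov's proof estimates volumes in a Picard group of rank three. Our proof follows a collection down the tower instead. We show that a collection on $X_{r+1}$ contracts to a collection on $X_r$ and loses at most two members. We then record the degrees on $C_r$ of the differences of consecutive members. This \emph{gap cycle} is a numerical version of the toric systems of Hille and Perling \cite{HP2}. When two members are lost, the two gap cycles are related by an explicit move, which plays the role of their augmentation. Finally, no cycle admits infinitely many moves. The description of acyclic line bundles by sets of negative rays is standard, see \cite{BH,E,ABKW}.

We have not tried to optimize the number $1420$. Our results concern line bundles only, and they do not decide whether every smooth projective toric variety has a tilting bundle with summands of higher rank.

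Section \ref{sect 2} collects the known facts that we use. In section \ref{sect 3}, we define the threefolds $X_r$ and study their acyclic line bundles. Section \ref{sect 4} contains the contraction theorem, and section \ref{sect 5} the bound on the number of moves. The three theorems are proved in section \ref{sect 6}.

\section{Preliminaries and notation}\label{sect 2}

We work over an algebraically closed field $k$ of any characteristic. Picard groups are written additively, and $K_X$ denotes the canonical class.

\subsection{Exceptional collections}
Let $X$ be a smooth projective toric variety. A line bundle $L$ is called \emph{acyclic} if $H^i(X,L)=0$ for all $i$, including $i=0$. By Serre duality, $L$ is acyclic if and only if $K_X-L$ is acyclic.

Since $H^i(X,\OO_X)=0$ for $i>0$, every line bundle is an exceptional object. Thus a sequence $\cL=(L_1,\dots,L_n)$ of line bundles is an \emph{exceptional collection} if and only if $L_s-L_t$ is acyclic for all $s<t$. It is \emph{full} if it generates $D^b(X)$. The classes of the $L_t$ are linearly independent in $K_0(X)$. Hence $n\le\rk K_0(X)$, with equality if $\cL$ is full. The rank of $K_0(X)$ is the number of maximal cones of the fan.

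As in the theory of helices \cite{BP}, we extend $\cL$ to all $t\in\ZZ$ by
\[
L_{t+n}=L_t-K_X .
\]
By Serre duality, any $n$ consecutive members of the extended sequence form an exceptional collection. We call it a \emph{rotation} of $\cL$.

\subsection{Cohomology on toric varieties}
Let $U$ be a smooth toric variety. We identify the rays of its fan with their primitive generators $\rho$, and we view the fan as a simplicial complex on the set of rays. Let $D=\sum d(\rho)D_\rho$ be an invariant divisor, and let $u$ be a character.

\begin{thm}[{\cite[Theorem 9.1.3]{CLS}}]\label{thm coh}
The weight space $H^i(U,\OO(D))_u$ is the reduced cohomology group $\widetilde H^{i-1}$ of the full subcomplex on the rays $\rho$ with $\langle u,\rho\rangle+d(\rho)<0$.
\end{thm}

\subsection{Blow-ups along rational curves}
Let $\beta\colon X'\to X$ be the blow-up of a smooth threefold along a curve $C\cong\PP^1$, with exceptional divisor $E$. Every line bundle on $X'$ can be written uniquely as $\beta^*M+eE$, and $K_{X'}=\beta^*K_X+E$.

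\begin{lemma}\label{lem neutral}
Suppose that $e\in\{0,1\}$, or that $e=-1$ and $M\cdot C=-1$. Then $\beta^*M+eE$ is acyclic if and only if $M$ is acyclic.
\end{lemma}

\begin{proof}
We have $R\beta_*\OO(eE)=\OO_X$ for $e=0,1$, and $R\beta_*\OO(-E)$ is the ideal sheaf of $C$. If $M\cdot C=-1$, then the restriction of $M$ to $C$ has no cohomology.
\end{proof}

\section{A tower of toric threefolds}\label{sect 3}

\subsection{Definition of the threefolds}
Let $Y=\PP^1\times\PP^2$. The rays of its fan in $\ZZ^3$ are $\pm e_1$ for the first factor, and $e_2,\ e_3,\ -e_2-e_3$ for the second. Let $o\in Y$ be the fixed point of the cone $\langle e_1,e_2,e_3\rangle$, and let $z_1,z_2,z_3$ be the coordinates on the corresponding chart. All new rays will lie in one plane, and we abbreviate
\[
[a,b]=(a,a,b).
\]
In particular, $e_3=[0,1]$ and $e_1+e_2=[1,0]$. Put
\[
v_1=[1,1],\quad v_2=[1,2],\quad v_3=[2,3],\quad v_r=v_1+(r-3)v_3\ \ (r\ge4).
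\]

\begin{dfn}\label{def tower}
Let $X_1$ be the blow-up of $Y$ at $o$; its new ray is $v_1$. For $r\ge1$, let $X_{r+1}$ be the blow-up of $X_r$ along the invariant curve $C_r$ given by the cone
\[
\langle v_1,e_3\rangle\ \ (r=1),\qquad \langle v_1,v_2\rangle\ \ (r=2),\qquad \langle v_1,v_3\rangle\ \ (r=3),\qquad \langle v_r,v_3\rangle\ \ (r\ge4).
\]
The new ray of $X_{r+1}$ is $v_{r+1}$.
\end{dfn}

The morphism $f\colon X_r\to Y$ is an isomorphism away from $o$. We call $v_1,\dots,v_r$ and $e_3$ the \emph{plane rays} of $X_r$, and we order them by the slope $b/a$. For $r\geq4$, the order is
\[
v_1<v_4<v_5<\dots<v_r<v_3<v_2<e_3 .
\]
The maximal cones over $o$ are $\langle e_1,e_2,v_1\rangle$ and the cones $\langle e_i,\rho,\rho'\rangle$, where $i=1,2$ and $\rho<\rho'$ are consecutive plane rays. Thus the full subcomplex on the plane rays is a path, and
\[
\rk K_0(X_r)=2r+6 .
\]

Every line bundle on $X_r$ has a unique expression
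\begin{equation}\label{eq L}
L=f^*\OO(m,m')+D,\qquad D=\sum_{i=1}^r d(v_i)D_{v_i}.
\end{equation}
We set $d(e_3)=0$.

Let $\rho=[a,b]<\rho'=[a',b']$ be consecutive plane rays, and let $C$ be the curve of the cone $\langle\rho,\rho'\rangle$. Since $ab'-a'b=1$, we have
\begin{equation}\label{eq wall}
e_1+e_2=[1,0]=b'\rho-b\rho'.
\end{equation}
The curve $C$ is contracted by $f$, and therefore
\begin{equation}\label{eq degree}
L\cdot C=-b'\,d(\rho)+b\,d(\rho').
\end{equation}

\subsection{Acyclic line bundles}
We first show that an acyclic line bundle has very little cohomology over the point $o$.

\begin{lemma}\label{lem local}
Let $L$ be an acyclic line bundle on $X_r$, written as in \eqref{eq L}.
\begin{enumerate}[\upshape (a)]
\item $R^1f_*\OO(D)=0$.
\item The sheaf $f_*\OO(D)$ is either $\OO_Y$ or the maximal ideal of $o$. In the second case, $(m,m')=(0,0)$.
\end{enumerate}
\end{lemma}

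\begin{proof}
The sheaf $I=f_*\OO(D)$ is a monomial ideal which is trivial away from $o$, and $f_*L=I\otimes\OO(m,m')$.

Part (a). Let $\pi\colon Y\to\PP^1$ be the projection. Line bundles on $\PP^2$ have no $H^1$, so $R^1(\pi f)_*L$ is a torsion sheaf. Its space of sections is a quotient of $H^1(X_r,L)=0$, so it vanishes. The Leray spectral sequence for $\pi\circ f$ now gives an injection
\[
\pi_*R^1f_*L\longrightarrow R^2\pi_*(f_*L)\cong R^2\pi_*\OO(m,m').
\]
The source is torsion and the target is locally free. Hence $R^1f_*L$, which is supported at $o$, is zero.

Part (b). The groups $H^0(Y,f_*L)$ and $H^1(Y,f_*L)$ embed into the cohomology of $L$, so they vanish. Thus the restriction map
\[
H^0(Y,\OO(m,m'))\longrightarrow k[z_1,z_2,z_3]/I
\]
is bijective. Suppose that $I\neq\OO_Y$. Then $m,m'\ge0$, and the monomials outside $I$ are exactly the $z^u$ with $u_1\le m$ and $u_2+u_3\le m'$.

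Every $v_i$ has the form $(a,a,b)$. Hence the condition $z^u\in I$ depends only on $u_1+u_2$ and $u_3$. From $z_1^{m+1}\in I$ we get $z_1^mz_2\in I$, so that $m'=0$. Then $z_2\in I$, hence $z_1\in I$, and $m=0$.
\end{proof}

For $\lambda=(j,i)\in\ZZ^2$, put $\lambda([a,b])=ja+ib$. Given $L$ and $\lambda$, we say that a plane ray $\rho$ is \emph{negative} if $\lambda(\rho)+d(\rho)<0$, and \emph{non-negative} otherwise. The next lemma restricts these signs for every $\lambda$ with $j\neq-1$.

\begin{lemma}\label{lem signs}
Let $L$ be an acyclic line bundle on $X_r$, and let $\lambda=(j,i)$.
\begin{enumerate}[\upshape (a)]
\item If $j\ge0$ and some negative ray precedes a non-negative ray, then $\lambda=(0,0)$, $(m,m')=(0,0)$, and the negative rays are consecutive.
\item If $j\le-2$ and some non-negative ray precedes a negative ray, then $\lambda=(-2,-1)$, and the non-negative rays are consecutive.
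\end{enumerate}
\end{lemma}

\begin{proof}
Part (a). Apply Theorem \ref{thm coh} to the preimage in $X_r$ of the chart at $o$, with the character $u=(j,0,i)$. The rays $e_1,e_2$ do not belong to the subcomplex, so its vertices are the negative plane rays. By Lemma \ref{lem local}(a) it is connected, which means that the negative rays are consecutive. One of them precedes a non-negative ray, so the last ray $e_3$ is non-negative, that is, $i\ge0$. Thus $z^u$ is a monomial which does not lie in $f_*\OO(D)$. By Lemma \ref{lem local}(b), we have $u=0$ and $(m,m')=(0,0)$.

Part (b). The acyclic line bundle $K_{X_r}-L$ has coefficients $d'([a,b])=2a+b-1-d([a,b])$. For $\lambda'=(-2-j,-1-i)$, we have
\[
\lambda'(\rho)+d'(\rho)=-1-\big(\lambda(\rho)+d(\rho)\big).
\]
So all signs are reversed, and the claim follows from (a) applied to $K_{X_r}-L$ and $\lambda'$.
\end{proof}

\subsection{Properties of the blow-ups}
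In this subsection, $\beta\colon X_{r+1}\to X_r$ denotes the blow-up of $C_r$, and $E$ its exceptional divisor.

\begin{prop}\label{prop key}
Let $L=\beta^*M+eE$ be acyclic, with $e<0$. Then $e=-1$, and either $M=0$ or $M\cdot C_r=-1$.
\end{prop}

\begin{proof}
Let $C_r$ be given by $\rho=[a,b]<\rho'=[a',b']$. The coefficients of $L$ on the rays of $X_r$ are those of $M$, and
\[
d(\rho+\rho')=d(\rho)+d(\rho')+e .
\]
Let $\lambda=(j,i)$ be defined by $\lambda(\rho)=-d(\rho)$ and $\lambda(\rho')=-d(\rho')$. By \eqref{eq wall} and \eqref{eq degree}, we have $j=M\cdot C_r$.

For this $\lambda$, the ray $\rho+\rho'$ is negative and its neighbors $\rho,\rho'$ are non-negative. By Lemma \ref{lem signs}, such a pattern can occur only if $j=-1$ or $\lambda=0$. In particular, $j\in\{-1,0\}$.

Suppose that $e\le-2$. Let $\rho^*,\rho'^*$ be the basis dual to $\rho,\rho'$. Then $\lambda+\rho^*$ and $\lambda+\rho'^*$ produce the same pattern. By \eqref{eq wall}, their first coordinates are $j+b'$ and $j-b$. So the three distinct numbers $j-b$, $j$, $j+b'$ lie in $\{-1,0\}$, which is absurd. Hence $e=-1$.

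It remains to show that $M=0$ if $j\ne-1$. In this case $\lambda=0$, so $d(\rho)=d(\rho')=0$. Lemma \ref{lem signs}(a) shows that $(m,m')=(0,0)$ and that $d\ge0$ on all plane rays except $\rho+\rho'$. For $r\le2$, the rays $v_1,\dots,v_r$ are among $\rho,\rho'$, and we are done.

Let $r\ge3$, so that $\rho'=v_3$. If $d(v_2)>0$, then for the form $(1,-1)$ the ray $v_3$ is negative and $v_2$ is non-negative. This contradicts Lemma \ref{lem signs}(a). Next suppose that $d(\sigma)>0$ for a plane ray $\sigma<\rho$. The form $(-3,2)$ takes the value $0$ on $v_3$ and $-1$ on $v_1$, hence the value $-1$ on both $\sigma$ and $\rho$. For this form, $\sigma$ is non-negative and $\rho$ is negative, which contradicts Lemma \ref{lem signs}(b). Thus $M=0$.
\end{proof}

\begin{cor}\label{cor orth}
If $L$ and $-L$ are both acyclic on $X_r$, then $L$ is pulled back from $Y$. In particular, $L\cdot C_r=0$.
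\end{cor}

\begin{proof}
We use induction on $r$. Let $r=1$. Replacing $L$ by $-L$, we may assume that $d(v_1)\le0$. If $d(v_1)<0$, then Lemma \ref{lem signs}(a) with $\lambda=0$ gives $(m,m')=(0,0)$. Then $-L$ is effective, a contradiction.

Now let $L=\beta^*M+eE$ be a line bundle on $X_{r+1}$ such that $\pm L$ are acyclic. We may assume that $e\le0$. If $e=0$, the induction hypothesis applies to $M$. Suppose that $e<0$. Then $e=-1$, and $M\ne0$ because $E$ is effective. So $M\cdot C_r=-1$, by Proposition \ref{prop key}. By Lemma \ref{lem neutral}, both $M$ and $-M$ are acyclic. The induction hypothesis gives $M\cdot C_r=0$, a contradiction.
\end{proof}

\section{Contracting exceptional collections}\label{sect 4}

\subsection{Gap cycles and moves}
A \emph{cycle} is a finite, cyclically ordered sequence of integers, and a \emph{run} is a sequence of consecutive entries.

\begin{dfn}
The \emph{gap cycle} $\gamma(\cL)$ of an exceptional collection $\cL=(L_1,\dots,L_n)$ of line bundles on $X_r$ is the cycle with entries
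\[
(L_{t+1}-L_t)\cdot C_r,\qquad t\in\ZZ/n\ZZ .
\]
\end{dfn}

Rotations of $\cL$ have the same gap cycle.

\begin{dfn}\label{def move}
Let $R=(g_1,\dots,g_l)$ be a run in a cycle, not equal to the whole cycle. Suppose that the partial sums $h_i=g_1+\dots+g_i$ lie in $\{0,1\}$ and that $h_l=1$. Put
\[
\e_0=1,\qquad \e_i=h_i\quad(0<i<l),\qquad \e_l=0 .
\]
The entry before $R$ and the entry after $R$ are called the \emph{outer entries}. The \emph{move} at $R$ consists of the following steps.
\begin{enumerate}[\upshape (i)]
\item Replace each $g_i$ by $g_i+3(\e_{i-1}-\e_i)$.
\item Add $3$ to each outer entry; if the two coincide, add $6$.
\item Insert a new entry $-3$ at each end of $R$, between $R$ and the outer entry.
\end{enumerate}
\end{dfn}

\begin{ex}
The moves at the runs $(1)$ and $(0,1)$ are
\begin{align*}
(\dots,x,\,1,\,y,\dots)&\longmapsto(\dots,x+3,\,-3,\,4,\,-3,\,y+3,\dots),\\
(\dots,x,\,0,\,1,\,y,\dots)&\longmapsto(\dots,x+3,\,-3,\,3,\,1,\,-3,\,y+3,\dots).
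\end{align*}
In the second case the entry $1$ survives, so it can be used again.
\end{ex}

\subsection{The contraction theorem}

\begin{thm}\label{thm contract}
Let $r\ge3$, and let $\cL'$ be an exceptional collection of $n'$ line bundles on $X_{r+1}$. Then there is an exceptional collection $\cL$ of $n\ge n'-2$ line bundles on $X_r$ with the following property: if $n=n'-2$, then $\gamma(\cL')$ is obtained from $\gamma(\cL)$ by a move.
\end{thm}

\begin{proof}
Put $C=C_r$, and write the members of the extended sequence of $\cL'$ as $L_t=\beta^*M_t+e_tE$. Then
\[
M_{t+n'}=M_t-K_{X_r},\qquad e_{t+n'}=e_t-1 .
\]
After a rotation, we may assume that $1$ is the smallest index $t\in\ZZ$ with $e_t\le0$. Then $n'+1$ is the smallest index with $e_t\le-1$. So $e_1=0$, and $e_t\ge0$ for $1\le t\le n'$. Proposition \ref{prop key}, applied to $L_1-L_t$, shows that $e_t\in\{0,1\}$ for these $t$.

From now on, indices lie between $1$ and $n'$. We call $s<t$ \emph{twins} if $M_s=M_t$. In that case $(e_s,e_t)=(0,1)$, since $L_s-L_t$ is not effective. In particular, an index has at most one twin. If $s<t$ are not twins, then Proposition \ref{prop key} and Lemma \ref{lem neutral} show that $M_s-M_t$ is acyclic and that
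\begin{equation}\label{eq one}
(e_s,e_t)=(0,1)\quad\Longrightarrow\quad (M_t-M_s)\cdot C=1 .
\end{equation}

Twins are adjacent. Indeed, let $s<t$ be twins and let $s<w<t$. Then both $M_s-M_w$ and $M_w-M_t=M_w-M_s$ are acyclic, so $(M_w-M_s)\cdot C=0$ by Corollary \ref{cor orth}. This contradicts \eqref{eq one} for the pair $(s,w)$ if $e_w=1$, and for the pair $(w,t)$ if $e_w=0$.

Removing the repetitions from $(M_1,\dots,M_{n'})$ therefore gives an exceptional collection $\cL$ on $X_r$. If $(p,p+1)$ and $(q,q+1)$ are twins with $p<q$, then \eqref{eq one} for the pair $(p,q+1)$ gives
\[
(M_q-M_p)\cdot C=1 .
\]
This cannot hold for all three pairs among three sets of twins. So there are at most two sets of twins, and $\cL$ has length $n\ge n'-2$.

Now suppose that there are two, say $(p,p+1)$ and $(q,q+1)$ with $p<q$. Put $H_t=(M_t-M_p)\cdot C$, so that $H_p=0$ and $H_q=1$. We use \eqref{eq one} to find all the $e_t$.
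\begin{itemize}
\item If $t<p$ and $e_t=0$, the pairs $(t,p+1)$ and $(t,q+1)$ give $H_t=-1$ and $H_t=0$. This is impossible. Since $e_1=0$, we conclude that $p=1$.
\item If $t>q+1$ and $e_t=1$, the pairs $(p,t)$ and $(q,t)$ give $H_t=1$ and $H_t=2$. So $e_t=0$ for all $t>q+1$.
\item Let $p+1<t<q$. If $e_t=0$, the pair $(t,q+1)$ gives $H_t=0$. If $e_t=1$, the pair $(p,t)$ gives $H_t=1$. So $e_t=H_t$.
\end{itemize}
Let $R$ be the run of $\gamma(\cL)$ formed by the gaps between $M_p$ and $M_q$. Its partial sums are $H_3,\dots,H_q$, so it satisfies the conditions of Definition \ref{def move}. Moreover,
\[
(e_1,\dots,e_{n'},e_{n'+1})=(0,\ \e_0,\dots,\e_l,\ 1,\ 0,\dots,0,\ -1),
\]
where the last block of zeros may be empty.

The curve $C_{r+1}$ is given by the rays $v_{r+1}<v_3=[2,3]$, and it maps isomorphically onto $C$. By \eqref{eq degree} we have $E\cdot C_{r+1}=-3$. Hence
\[
(L_{t+1}-L_t)\cdot C_{r+1}=(M_{t+1}-M_t)\cdot C+3(e_t-e_{t+1}).
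\]
The two sets of twins contribute the two new entries $-3$. The entries of $R$ change as in step (i) of Definition \ref{def move}, the outer entries change as in step (ii), and all other entries are unchanged.
\end{proof}

\section{A bound on the number of moves}\label{sect 5}

We regard an entry of a cycle as keeping its identity during a move, although its value may change. The following properties of the move at a run $R$ follow from the definition.
\begin{itemize}
\item[(M1)] Before the move, all entries of $R$ lie in $\{-1,0,1\}$, and at least one equals $1$.
\item[(M2)] Entries change by multiples of $3$, and entries outside $R$ do not decrease.
\item[(M3)] Some entry of $R$ increases by $3$, and so becomes at least $2$.
\item[(M4)] A non-zero entry can become zero only if it is an outer entry. After the move, each outer entry is adjacent to a new entry $-3$, which separates it from $R$.
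\end{itemize}
Property (M3) holds because the sequence $\e_0,\dots,\e_l$ goes from $1$ to $0$.

\begin{thm}\label{thm moves}
Starting from a cycle with $n$ entries, at most $10n^2-2n$ successive moves are possible.
\end{thm}

\begin{proof}
Call an entry \emph{dead} if it is at least $2$, and \emph{special} if it is not divisible by $3$. A move \emph{kills} the entries which it makes dead. By (M1) and (M2), dead entries stay dead. The set of special entries never changes, and it has at most $n$ elements.

By (M3), there is a dead entry after the first move, and we consider the moves from then on. The maximal runs without dead entries are linearly ordered; we call them \emph{cells}. If a cell contains special entries, its \emph{core} is the run from the first of them to the last. Its two \emph{tails} are the maximal runs of zeros just before and just after the core. The run $R$ of a move lies in one cell and meets its core, by (M1). Each outer entry is dead or lies in the same cell. We call the move \emph{major} if it kills an entry of a core, and \emph{minor} otherwise.

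\smallskip
\emph{Step 1. There are at most $2n-1$ major moves.}
Consider the sum of the numbers $2s-1$, taken over all cells with $s\ge1$ special entries. It is non-negative and at most $2n-1$. A move can only remove special entries from a cell or distribute them over several cells, and a major move does one of these. So the sum never increases, and it decreases at every major move.

\smallskip
Let $Z$ be the set of zero entries which lie in a core or in a tail.

\smallskip
\emph{Step 2. An entry which lies in $Z$ after a move either lay in $Z$ before or is an outer entry.}
Let $x$ be such an entry, and suppose that it is not outer. By (M4), it was zero before the move. If it lay in a core, we are done. Otherwise it does not lie in a core after the move either, so it lies in a tail. Then $x$ is joined to a special entry by a run of zeros. No entry strictly between the two is outer, since it would be adjacent to an entry $-3$. By (M4), all these entries were zero before the move. Hence $x$ lay in a tail.

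\smallskip
\emph{Step 3. A minor move does not increase $|Z|$, and it decreases the total length of the tails.}
Such a move does not change the endpoints of any core. By (M3), it kills an entry $x$ of $R$. This entry lies outside the core, say before it. Since $R$ meets the core and the non-special entries of $R$ are zero, $x$ lay in a tail. So $x$ leaves $Z$.

After the move, the outer entry before $R$ is dead or lies in a cell without special entries. So it is not in $Z$. By Step 2, at most one entry enters $Z$, and $|Z|$ does not increase. The outer entry after $R$ either lies in the core or is separated from the core by a new entry $-3$. So it is not in a tail. By Step 2 again, no entry enters a tail, while $x$ has left one.

\smallskip
After the first move we have $|Z|\le n$. By Step 2, a major move increases $|Z|$ by at most $2$. By Steps 1 and 3, we therefore always have
\[
|Z|\le n+2(2n-1)=5n-2 .
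\]
By Step 3, at most $5n-2$ minor moves can occur in succession. The total number of moves is thus at most
\[
1+(2n-1)+2n(5n-2)=10n^2-2n.\qedhere
\]
\end{proof}

\section{Proofs of the main results}\label{sect 6}

\subsection{Threefolds}

\begin{proof}[Proof of Theorem 1]
Put $\delta(r)=2r+6-\ell(r)\ge0$. By Theorem \ref{thm contract}, we have $\ell(r+1)\le\ell(r)+2$ for $r\ge3$. So $\delta$ is non-decreasing in this range.

Let $3\le r_0<r$, and suppose that $\delta(r_0)=\delta(r)$. Take an exceptional collection of $\ell(r)$ line bundles on $X_r$, and contract it $r-r_0$ times by Theorem \ref{thm contract}. Each step loses at most two members. The resulting collection on $X_{r_0}$ has length at most $\ell(r_0)=\ell(r)-2(r-r_0)$. Hence each step loses exactly two members. Read in the opposite order, the gap cycles form a sequence of $r-r_0$ moves starting from a cycle with $\ell(r_0)$ entries. Theorem \ref{thm moves} gives
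\begin{equation}\label{eq bound}
r-r_0\le10\,\ell(r_0)^2-2\,\ell(r_0).
\end{equation}
Therefore $\delta$ is not eventually constant, and it tends to infinity.

If $r>3$ and $\delta(r)=0$, then $\delta(3)=0$ and $\ell(3)=12$. Now \eqref{eq bound} gives $r-3\le1416$. So $\delta(r)>0$ for $r\ge1420$.
\end{proof}

\begin{proof}[Proof of Theorem 3]
Let $(M_1,\dots,M_6)$ be the pullback to $X_1$ of the full exceptional collection $\OO(m,m')$, $0\le m\le1$, $0\le m'\le2$, on $Y$, ordered lexicographically. Let $E\cong\PP^2$ be the exceptional divisor, and consider
\[
(M_1+E,\ M_1+2E,\ M_2,\ M_2+E,\ M_3,\ M_4,\ M_5,\ M_6).
\]
The difference of an earlier and a later member is either $-E$, or $M_s-M_t+eE$ with $s<t$ and $0\le e\le2$. All these line bundles are acyclic, so the collection is exceptional. The category which it generates contains $\OO_E(E)$ and $\OO_E(2E)$, and hence all the $M_t$. By Orlov's blow-up formula \cite{O}, these objects generate $D^b(X_1)$.

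By Theorem 1, there is thus a largest $r$ such that $X_r$ has a full exceptional collection of line bundles. We take $X=X_r$ and $C=C_r$.
\end{proof}

\subsection{Other dimensions}

\begin{proof}[Proof of Theorem 2]
On $\PP^1$, the collection $(\OO,\OO(1))$ is full. Every smooth projective toric surface has a full exceptional collection of line bundles \cite{HP2}.

For $n=3$ we use Theorem 1. Let $n\ge4$, and put $W=X_r\times\PP^{n-3}$ with $r\ge1420$. Consider an exceptional collection of line bundles $L_t\boxtimes\OO(c_t)$ on $W$. If $c_s\equiv c_t$ modulo $n-2$, then $\OO(c_s-c_t)$ is not acyclic on $\PP^{n-3}$. By the K\"unneth formula, the bundles $L_t$ for which $c_t$ lies in a given residue class form an exceptional collection on $X_r$. The length of the collection on $W$ is therefore at most
\[
(n-2)\,\ell(r)<(n-2)(2r+6)=\rk K_0(W),
\]
and the collection is not full.
\end{proof}

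\end{document}
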